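\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\hq}{/\!/}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator*{\hocolim}{hocolim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{note}{Note}

\begin{document}

\title{From Circles to Annuli --- A Holomorphic Mather--Thurston Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

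\begin{abstract}
The Neretin--Segal semigroup of annuli plays the role of a complexification of
the group of real analytic diffeomorphisms of the circle. We show that, as a
discrete semigroup, it is classified by the equivariant free loop space of
Haefliger's space of framed holomorphic structures of codimension one.
Consequently no power of its Euler class vanishes rationally. This answers
the complex analogue of a question of Ghys on analytic flat circle bundles.
The question for the real group is not settled here.
\end{abstract}

\maketitle

\section*{Contents}

\quad1. Annuli

\quad2. The Euler Class

\quad3. Holomorphic Haefliger Structures

\quad4. Thickening

\quad5. Corrugation

\quad6. The Classifying Space

\quad7. Applications and Examples

\section*{Introduction}

This paper determines the homotopy type of the classifying space of the
semigroup of annuli, taken with the discrete topology.

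Let $G$ be the group of orientation preserving real analytic diffeomorphisms
of $S^1$. No Lie group complexifies $G$. Neretin [Ne] and Segal [S$_2$] found
a substitute, whose elements are complex annuli with parametrized boundary
and whose product is sewing. We write $M$ for this monoid, with $G$ adjoined as
its group of units. Both $G$ and $M$ are {\sl discrete} throughout. Let
$\Gamma$ be the groupoid of germs of biholomorphisms of $\C$, and let $F$ be
the homotopy fibre of the map $B\Gamma\to B\C^*$ which classifies the normal
bundle. The main result is a weak homotopy equivalence
$$
BM\ \simeq\ LF\hq S^1 ,
$$
where $LF$ is the free loop space and $\hq S^1$ is the Borel construction for
the rotation of loops. It follows that {\sl every power of the Euler class is
non-zero in $H^*(BM;\Q)$.}

Ghys asked whether the powers of the Euler class are non-zero in
$H^*(BG;\Q)$. Thurston had claimed that the cube vanishes, but no proof was
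written down (see [N$_1$], [N$_2$]). Our result falls short of deciding this,
since the cycles we construct lie in $M$ and not in $G$. It does show that a
proof of vanishing must use the fact that the holonomy preserves the circle.
The holomorphic extension of the holonomy is not enough.

In \S1 we replace $M$ by a category $\cA$ of annuli and holomorphic
embeddings. In \S2 we define the Euler class of $M$ and check that it extends
that of $G$.

In \S3 we introduce three kinds of families of circles: ($\cE$) embedded
circles in an annulus, ($\cI$) circles with an immersive Haefliger structure,
and ($\cL$) circles with a framed Haefliger structure. Each has an underlying
homotopy type, called its shape, on which $S^1$ acts. The proof consists in
showing that all the arrows in the diagram
$$
BM\ \longleftarrow\ B\cA\ \longleftarrow\ \Sh\cE\hq S^1\ \longrightarrow\
\Sh\cI\hq S^1\ \longrightarrow\ \Sh\cL\hq S^1\ \longrightarrow\ LF\hq S^1
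$$
are weak equivalences.

In \S4 we compare $\cE$ with $\cI$ by means of the identity theorem. In \S5
we compare $\cI$ with $\cL$ by convex integration. The pieces are assembled
in \S6, and \S7 gives consequences.

The model for our theorem is that of Mather and Thurston [Ma], [T] for
$C^\infty$ diffeomorphisms. It gives a homology equivalence, and its proof
rests on fragmentation, which has no analytic counterpart. Morita [Mo] deduced
from it that the powers of the Euler class are rationally non-zero in the
$C^\infty$ case. The short deduction from constant loops, which we use in
\S7, is Nariman's (see [N$_2$]). In the real analytic case Haefliger's
classifying space is aspherical [H]. Nariman [N$_1$] proved that the powers of
the Euler class of $G$ are non-zero integrally, and Kitano, Mitsumatsu and
Morita [KMM] showed that rational vanishing would force much torsion in the
homology of $G$. Discrete monoids of embeddings were introduced into this
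subject by Segal [S$_1$], and the comparison of sheaves through their
concordance classes follows Madsen and Weiss [MW].

\begin{note}
We use Quillen's Theorem A [Q]: a functor $p$ induces a homotopy equivalence
of classifying spaces if all the comma categories $p/y$ are contractible. We
call a category {\sl directed} if it is non-empty, has at most one morphism
from any object to any other, and any two objects receive morphisms from a
third. A directed category is contractible [Q].
\end{note}

\section{Annuli}

Let $S^1\subset\C$ be the unit circle. Recall that the boundary of a compact
bordered Riemann surface has a canonical real analytic structure.

\begin{defn}
An \textbf{annulus} is a compact Riemann surface diffeomorphic to
$S^1\times[0,1]$, with real analytic parametrizations of its two boundary
circles by $S^1$. One of them, called \textbf{outgoing}, agrees with the
boundary orientation. The other, called \textbf{incoming}, does not.
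Isomorphic annuli are identified. We let $M$ be the disjoint union of $G$ and
the set of annuli.
\end{defn}

The product $m'm$ is formed by sewing the outgoing circle of $m$ to the
incoming circle of $m'$. An element of $G$ is regarded as a circle with two
parametrizations, so that multiplying by it changes a boundary
parametrization. Thus $M$ is a monoid. The two boundary parametrizations of an
annulus determine the same generator of its first homology, which we call
\textbf{positive}.

By the identity theorem, a holomorphic map on an annulus is determined by its
values on any arc, which may lie in the boundary. In particular an annulus has
no automorphisms.

\begin{defn}
The \textbf{category of annuli} $\cA$ has the annuli as objects. A morphism
$m\to m'$ is a pair $(a,b)\in M\times M$ with $m'=bma$. Composition is
$(a',b')\circ(a,b)=(aa',b'b)$.
\end{defn}

A morphism gives a holomorphic embedding of $m$ in $m'$. It is determined by
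this embedding, since $a$ and $b$ are the parts of $m'$ on the two sides of
$m$. Conversely, consider a holomorphic embedding of $m$ in the interior of
$m'$ which extends analytically over the boundary and preserves the positive
generator. It arises from a morphism in this way.

\begin{lem}\label{collar}
The subcategory $\cA_{\rm out}\subset\cA$, consisting of all objects and the
morphisms $(a,1)$, is directed. So is the subcategory $\cA_{\rm in}$ with
morphisms $(1,b)$.
\end{lem}

\begin{proof}
The embedding given by $(a,1)$ commutes with the outgoing parametrizations, so
there is at most one. The outgoing parametrization of an annulus extends to a
holomorphic embedding of $\{1-\epsilon\le|z|\le1\}$ for all small $\epsilon$.
Hence a thin round annulus maps to any two given objects. The proof for
$\cA_{\rm in}$ is the same.
\end{proof}

\begin{prop}\label{AM}
The functor $p:\cA\to M$, $p(a,b)=b$, induces a homotopy equivalence
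$B\cA\simeq BM$.
\end{prop}

\begin{proof}
The comma category $p/*$ has as objects the pairs $(m,c)$ with $c\in M$. A
morphism $(m,c)\to(m',c')$ is a morphism $(a,b):m\to m'$ with $c=c'b$. Define
an endofunctor by $r(m,c)=(cm,1)$ and $r(a,b)=(a,1)$. The morphisms
$$
(1,c):(m,c)\ \longrightarrow\ (cm,1)
$$
form a natural transformation from the identity to $r$. Since $r$ factors
through the contractible category $\cA_{\rm out}$, the category $p/*$ is
contractible. Now apply Theorem A.
\end{proof}

\section{The Euler Class}

Every morphism of $\cA$ is a homotopy equivalence of surfaces preserving the
positive generator. Hence
\begin{equation*}
\hocolim_{m\in\cA}\ m\ \longrightarrow\ B\cA \tag{$*$}
\end{equation*}
is a quasifibration whose fibres are oriented homotopy circles.

\begin{defn}
The \textbf{Euler class} $e\in H^2(BM;\Z)=H^2(B\cA;\Z)$ is the Euler class
of $(*)$.
\end{defn}

\begin{prop}
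The restriction of $e$ to $BG$ is the Euler class of the universal flat
circle bundle.
\end{prop}

\begin{proof}
Let $\cA'$ be the category whose objects are pairs $(u,v)$ of annuli. A
morphism $(u,v)\to(u',v')$ is a triple $(a,g,b)\in M\times G\times M$ with
$$
u'=gua\qquad\text{and}\qquad v'=bvg^{-1}.
$$
There are functors $q:\cA'\to G$ and $j:\cA'\to\cA$ given by
$$
q(a,g,b)=g,\qquad j(u,v)=vu,\qquad j(a,g,b)=(a,b).
$$
The comma category $q/*$ is equivalent to
$\cA_{\rm out}\times\cA_{\rm in}$, so $q$ is a homotopy equivalence. Since
$bv=v'g$, the elements $v$ form a natural transformation from $q$ to $pj$, as
functors to $M$. Thus $j$ represents the inclusion $BG\to BM$.

The circle along which $u$ and $v$ are sewn is a deformation retract of $vu$,
and $(a,g,b)$ acts on it by $g$. So the pull-back of $(*)$ by $j$ is equivalent
to the pull-back of the universal flat circle bundle by $q$.
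\end{proof}

\section{Holomorphic Haefliger Structures}

For the first part of this section see [H]. The groupoid $\Gamma$ has the sheaf
topology.

\begin{defn}
A \textbf{$\Gamma$-structure} $h$ on a smooth manifold $Y$ is given by an open
cover $\{U_i\}$, smooth maps $f_i:U_i\to\C$, and a continuous cocycle
$g_{ij}:U_i\cap U_j\to\Gamma$ such that the germ $g_{ij}(y)$ carries $f_j(y)$
to $f_i(y)$. An isomorphism between two structures is an extension of their
cocycles to the disjoint union of the two covers.
\end{defn}

The derivatives of the $g_{ij}$ define the \textbf{normal bundle} $\nu$, a
complex line bundle. The $df_i$ define a real linear map $dh:TY\to\nu$. A
\textbf{framing} of $h$ is a nowhere vanishing section of $\nu$. The charts of
a Riemann surface $W$ form a $\Gamma$-structure $h_W$ on $W$.

Every $\Gamma$-structure has a \textbf{graph}. This is an open disc bundle
$N\subset\nu$ with a transversely holomorphic foliation $\cF$ of real
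codimension two, transverse to the fibres, whose pull-back by the zero section
is $h$. We write $\pi$ for the projection of $TN$ onto the normal bundle of
$\cF$. It is an isomorphism on vertical vectors, and along the zero section it
is the identity of $\nu$.

\begin{defn}
Suppose $\partial$ is a nowhere vanishing vector field on $Y$, and set
$\partial h=dh(\partial)$. Then $h$ is \textbf{immersive} if $\partial h$ is a
framing. On $X\times S^1$ we always take $\partial=\partial/\partial\theta$.
\end{defn}

For an annulus $m$, let $\Emb(m)$ be the space of smooth embeddings of $S^1$ in
the interior of $m$ which represent the positive generator. Evaluation at
$1\in S^1$ is a homotopy equivalence $\Emb(m)\to m$ (see [Gra]). The group
$S^1$ acts by rotating the parameter, and so the inclusion of any orbit is a
homotopy equivalence.

\begin{defn}
To a smooth manifold $X$ we attach four categories.
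\begin{itemize}
\item $\cH(X)$ is the groupoid of framed $\Gamma$-structures on $X$.
\item $\cL(X)=\cH(X\times S^1)$.
\item $\cI(X)$ is the groupoid of immersive $\Gamma$-structures on
$X\times S^1$.
\item $\cE(X)$ has as objects the pairs $(m,\gamma)$, where $m$ is an annulus
and $\gamma:X\times S^1\to m$ is smooth with every $\gamma_x\in\Emb(m)$. A
morphism $(m,\gamma)\to(m',\gamma')$ is a morphism of $\cA$ carrying $\gamma$
to $\gamma'$.
\end{itemize}
\end{defn}

The first three are stacks. There are maps
$$
\cE\ \longrightarrow\ \cI\ \longrightarrow\ \cL,\qquad
(m,\gamma)\mapsto\gamma^*h_m,\qquad h\mapsto(h,\partial h),
$$
which commute with the smooth action of $S^1$ by rotation of the parameter.

Taking nerves, we regard all four as presheaves of spaces on the category of
smooth manifolds. The \textbf{shape} of such a presheaf $\cP$ is
$$
\Sh\cP\ =\ \hocolim_{[n]\in\Delta^{\rm op}}\ \cP(\mathbf A^n),\qquad
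\mathbf A^n=\{t\in\R^{n+1}:\textstyle\sum t_i=1\}.
$$
We need the following standard properties.

\medskip
(A) $\Sh$ preserves homotopy colimits and finite products. The presheaf of
smooth maps into a manifold, or into $\Emb(m)$, has that space as its shape.

\smallskip
(B) Suppose a map of presheaves is a weak equivalence on germs at $0\in\R^n$
for every $n$. Then it induces a weak equivalence of shapes. Indeed, such maps
are generated by hypercovers [DHI], and the homotopy colimit of a hypercover of
a manifold is that manifold [DI].

\smallskip
(C) If $\cP$ is a stack, then for every manifold $X$ the natural map
$$
\Sh\,\cP(X\times-)\ \longrightarrow\ \Map(X,\Sh\cP)
$$
is a weak equivalence [BBP]. In particular $[X,\Sh\cP]$ is the set of
concordance classes of objects of $\cP(X)$.

\medskip
Here two objects are \textbf{concordant} if they are isomorphic to the
restrictions to $X\times0$ and $X\times1$ of an object over $X\times\R$.

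\begin{lem}\label{ends}
{\rm(i)} There is an $S^1$-equivariant weak equivalence $\Sh\cL\to LF$.

{\rm(ii)} The projection $\Sh\cE\hq S^1\to B\cA$ is a weak equivalence. It
identifies $e$ with the Euler class of the circle bundle
$\Sh\cE\to\Sh\cE\hq S^1$.
\end{lem}

\begin{proof}
(i) The stack $\cH$ is presented by the action of $\Gamma$ on the space
$\C\times\C^*$ of non-zero tangent vectors of $\C$. By (A) and (B) its shape is
the classifying space of this action. That space is the principal
$\C^*$-bundle of the normal bundle over $B\Gamma$, which is $F$. The evaluation
$\cL\times S^1\to\cH$ is invariant under the diagonal rotation. So the adjoint
map $\Sh\cL\to LF$ is equivariant, and it is a weak equivalence by (C).

(ii) The nerve of $\cE(X)$ is the homotopy colimit over $\cA$ of the sets of
smooth maps $X\to\Emb(m)$. By (A),
$$
\Sh\cE\simeq\hocolim_{\cA}\ \Emb(m)\qquad\text{and}\qquad
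\Sh\cE\hq S^1\simeq\hocolim_{\cA}\ \bigl(\Emb(m)\hq S^1\bigr).
$$
Each $\Emb(m)\hq S^1$ is contractible, which gives the first assertion. The
evaluations $\Emb(m)\to m$ are natural homotopy equivalences, and they identify
the circle bundle with $(*)$.
\end{proof}

\section{Thickening}

We now show that a small family of immersive circles is a family of curves in
one fixed annulus, and that the annulus is essentially unique.

\begin{prop}\label{thick}
The map $\Sh\cE\to\Sh\cI$ is a weak equivalence.
\end{prop}

\begin{proof}
By (B) it suffices to consider germs at $0\in\R^n$. Let $h$ be an immersive
structure on $U\times S^1$, where $U$ is a neighborhood of $0$ which we are
free to shrink. The comma category over $h$ consists of the triples
$(m,\gamma,\phi)$, where $\phi:\gamma^*h_m\cong h$. By Theorem A it is enough
to show that this category is directed.

\medskip\noindent
{\bf Existence:} Let $(N,\cF)$ be the graph of $h$, and let $\xi(\theta)$ be
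the value of $\partial h$ at $(0,\theta)$. Map
$W=S^1\times(-\epsilon,\epsilon)$ into $N$ by sending $(\theta,t)$ to the
vector $t\,i\xi(\theta)$ in the fibre over $(0,\theta)$. Along $t=0$ the
projection $\pi$ takes $\partial/\partial\theta$ to $\xi$ and
$\partial/\partial t$ to $i\xi$. So for small $\epsilon$, $W$ is an embedded
transversal to $\cF$ and inherits a complex structure.

A tubular neighborhood of $W$ in $N$ can be chosen with fibres inside the
leaves. On it $\cF$ is the pull-back of $h_W$. After shrinking $U$, the zero
section $U\times S^1$ lies in this neighborhood. Projecting it to $W$ gives a
map $\gamma$ with $\gamma^*h_W\cong h$. Since $\gamma_0$ is the inclusion of
$S^1\times0$, the curve $\gamma_x$ is embedded for $x$ near $0$.

Let $m\subset W$ be a compact annular neighborhood of $\gamma_0$ with real
analytic boundary. Exchanging the names of its two boundary circles reverses
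the positive generator. So they can be named and parametrized to make
$\gamma_0$ positive.

\medskip\noindent
{\bf Common refinement:} Let $(m,\gamma,\phi)$ and $(m',\gamma',\phi')$ be two
objects. The isomorphism $\phi'^{-1}\phi$ is a continuous family of germs of
biholomorphisms
$$
\psi_{x,\theta}:(m,\gamma(x,\theta))\ \longrightarrow\ (m',\gamma'(x,\theta)).
$$
Since $\gamma_0$ is an embedding, the germs $\psi_{0,\theta}$ form a section,
over the compact set $\gamma_0(S^1)$, of the sheaf of holomorphic maps to $m'$.
They are therefore the germs of a single holomorphic map $\psi$ defined near
that set. This map is locally invertible, and it is injective on
$\gamma_0(S^1)$ because $\psi\gamma_0=\gamma_0'$. Hence it is injective nearby.

Choose a thin compact annulus $m''$ around $\gamma_0$, with analytic boundary,
and parametrize it as before. The inclusion and $\psi$ give morphisms
$m''\to m$ and $m''\to m'$ of $\cA$. The set of $(x,\theta)$ for which
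$\psi_{x,\theta}$ is the germ of $\psi$ at $\gamma(x,\theta)$ is open and
contains $0\times S^1$. After shrinking $U$ it is all of $U\times S^1$, and
$\gamma$ has values in the interior of $m''$. Then $(m'',\gamma,\phi)$ maps to
both objects.

\medskip\noindent
{\bf Uniqueness of morphisms:} Two morphisms with the same source and target
give holomorphic embeddings which agree on the curve $\gamma_0$. They are
equal by the identity theorem.
\end{proof}

\section{Corrugation}

We use Gromov's convex integration theorem ([Gr, \S2.4], [EM, Ch.\ 18]). Let
$N\to Y$ be a smooth fibre bundle. A {\sl principal subspace} of the 1-jet
bundle is obtained by fixing a jet $\ell$ and a covector $\alpha\ne0$ on $Y$,
and taking all the jets $\ell+\alpha\otimes v$ with $v$ vertical. An open set
$\mathcal R$ of 1-jets is {\sl ample} if each path component of its
intersection with a principal subspace has that whole subspace as its convex
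hull.

The theorem concerns a section of an ample $\mathcal R$ which, near a closed set
$Z\subset Y$, is the jet of a section of $N$. It can be deformed within
$\mathcal R$, without change near $Z$, to the jet of a section of $N$.

\begin{lem}\label{corr}
Let $\partial$ be a nowhere vanishing vector field on $Y$. Let $(h,\xi)$ be a
framed $\Gamma$-structure on $Y$ with $\partial h=\xi$ near a closed set $Z$.
Then $(h,\xi)$ is concordant to $(h',\partial h')$ for some immersive $h'$, by
a concordance which is constant near $Z$. One may take $h'=s^*\cF$ for a
section $s$ of the graph $(N,\cF)$ of $h$.
\end{lem}

\begin{proof}
Regard a 1-jet of a section of $N$ as a point $n$ over $y$, together with a
linear lift $\ell:T_yY\to T_nN$. Set
$$
\mathcal R\ =\ \{(n,\ell):\ \pi\ell(\partial)\neq0\}.
$$
On a principal subspace the condition reads
$$
\pi\ell(\partial)+\alpha(\partial)\,\pi v\ \ne\ 0 .
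$$
If $\alpha(\partial)=0$, it holds for all $v$ or for none. Otherwise it holds
on the complement of one point in a real plane. This set is connected and its
convex hull is the plane. So $\mathcal R$ is open and ample.

A section $(s,\ell)$ of $\mathcal R$ determines the framed structure
$(s^*\cF,\pi\ell(\partial))$, and a homotopy of sections determines a
concordance. Let $s_0$ be the zero section, and choose a 1-form $\beta$ with
$\beta(\partial)=1$. Then
$$
\ell_0\ =\ ds_0+\beta\otimes(\xi-\partial h)
$$
satisfies $\pi\ell_0(\partial)=\xi$, and $\ell_0=ds_0$ near $Z$. Apply Gromov's
theorem to $(s_0,\ell_0)$.
\end{proof}

This is the step which requires complex rather than real charts. The
complement of a point in a line is not connected.

\begin{prop}\label{IL}
The map $\Sh\cI\to\Sh\cL$ is a weak equivalence.
\end{prop}

\begin{proof}
We first show that $\cI(X)\to\cL(X)$ is bijective on concordance classes.

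\medskip\noindent
{\bf Onto:} Apply Lemma \ref{corr} with $Y=X\times S^1$ and $Z=\emptyset$.

\medskip\noindent
{\bf One-to-One:} Suppose $(h_0,\partial h_0)$ and $(h_1,\partial h_1)$ are
concordant. By reparametrizing $\R$ we can make the concordance constant for
$t\le1/3$ and for $t\ge2/3$. Apply Lemma \ref{corr} with
$Y=X\times\R\times S^1$ and $Z=\{t\le0\}\cup\{t\ge1\}$. The result is an
immersive concordance from $h_0$ to $h_1$.

\medskip
By (C), the map $[S^k,\Sh\cI]\to[S^k,\Sh\cL]$ is now bijective for all $k\ge0$.
Haefliger and Sithanantham [HS] proved that $F$ is 2-connected. So
$\Sh\cL\simeq LF$ is connected and simply connected. The cases $k=0,1$ show
that the same is true of $\Sh\cI$. Free and based homotopy classes therefore
agree in both spaces, and the map is an isomorphism on homotopy groups.
\end{proof}

\section{The Classifying Space}

\begin{thm}\label{main}
There is a weak homotopy equivalence
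$$
BM\ \simeq\ LF\hq S^1
$$
under which $e$ is the pull-back of a generator of $H^2(\CP^\infty;\Z)$ by the
projection $LF\hq S^1\to\CP^\infty$.
\end{thm}

\begin{proof}
By Propositions \ref{thick} and \ref{IL} and Lemma \ref{ends}(i), the
$S^1$-equivariant maps
$$
\Sh\cE\ \longrightarrow\ \Sh\cI\ \longrightarrow\ \Sh\cL\ \longrightarrow\ LF
$$
are weak equivalences. They induce a weak equivalence
$\Sh\cE\hq S^1\to LF\hq S^1$ over $\CP^\infty$. Lemma \ref{ends}(ii) and
Proposition \ref{AM} complete the proof.
\end{proof}

\section{Applications and Examples}

\noindent
{\bf Powers of the Euler class.} A constant loop is a fixed point of the
action of $S^1$ on $LF$. It gives a section of $LF\hq S^1\to\CP^\infty$, and
Theorem \ref{main} yields the following.

\begin{thm}
The map $e:BM\to\CP^\infty$ has a homotopy section. In particular $\Z[e]$ is a
polynomial ring and a direct summand of $H^*(BM;\Z)$, and
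$$
e^k\ne0\quad\text{in }H^{2k}(BM;\Q)\qquad\text{for all }k .
$$
\end{thm}

\noindent
{\bf Low degree cases.} The section, together with the splitting of
$\Omega F\to LF\to F$, gives
$$
\pi_k(BM)\ \cong\ \pi_k(\CP^\infty)\oplus\pi_k(F)\oplus\pi_{k+1}(F).
$$

\textbf{Degree 1}: $BM$ is simply connected. So every homomorphism from $M$ to
a group, continuous or not, is trivial.

\textbf{Degree 2}: $H_2(BM;\Z)\cong\Z\oplus\pi_3(F)$. Thus for any abelian
group $K$,
$$
H^2(BM;K)\ \cong\ K\oplus\operatorname{Hom}(\pi_3(F),K).
$$
Bott [B] showed that $\pi_3(F)$ maps onto $\C$.

\medskip\noindent
{\bf Torsion and secondary classes.} Let $\mu_n\subset G$ be the group of
rotations of order dividing $n$. Suppose that $e^k$ vanishes in
$H^{2k}(BG;\Q)$. Then it is the Bockstein of a class in $H^{2k-1}(BG;\Q/\Z)$.
The restriction of this class to $\mu_n$ has order $n$, so
$H_{2k-1}(B\mu_n;\Z)$ injects into $H_{2k-1}(BG;\Z)$ (cf.\ [KMM]). In $M$ these
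torsion classes disappear.

\begin{prop}
The map $B\mu_n\to BM$ is zero on reduced integral homology.
\end{prop}

\begin{proof}
Let $m$ be a round annulus with its standard parametrizations, and let $\gamma$
be its central circle. The inclusion $\mu_n\to M$ lifts to $\cA$ by
$g\mapsto(g^{-1},g)$. This automorphism rotates $m$, and it acts on $\gamma$ by
rotation of the parameter. The framed structure
$(\gamma^*h_m,\partial\gamma)$ therefore descends to $S^1/\mu_n$, where it is
classified by a loop $\lambda:S^1/\mu_n\to F$.

Following the maps of \S6, we see that $B\mu_n\to LF\hq S^1$ is defined by the
$\mu_n$-fixed point $S^1\to S^1/\mu_n\to F$ of $LF$. Since $F$ is simply
connected, $\lambda$ is homotopic to a constant. So the map factors, up to
homotopy, through $\CP^\infty$. The reduced homology of $B\mu_n$ lies in odd
degrees and that of $\CP^\infty$ in even degrees.
\end{proof}

\noindent
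{\bf Example: Holonomy close to rotations.} Lemma \ref{corr} can also be used
directly, without any classifying spaces. Write
$A_r=\{z:|\log|z||<r\}$.

\begin{prop}
Let $P\to X$ be any principal circle bundle over a closed manifold. There is
an $r>0$ with the following property. For each $\epsilon>0$ there are a finite
cover $\{U_i\}$ of $X$, transition functions $t_{ij}$ for $P$, and algebraic
holomorphic embeddings $g_{ij}:A_r\to\C^*$, independent of the point of $X$,
such that:

{\rm(i)} $g_{ij}\circ g_{jk}=g_{ik}$ near $S^1$ whenever
$U_i\cap U_j\cap U_k\ne\emptyset$;

{\rm(ii)} $|g_{ij}(z)-t_{ij}(x)z|<\epsilon$ for all $z\in A_r$ and
$x\in U_i\cap U_j$.
\end{prop}

\begin{proof}
Let $\partial$ generate the circle action on $P$. Apply Lemma \ref{corr} to the
structure given by a constant map $P\to\C$, with the constant framing. Its
graph is $P\times\C$, so we obtain a function $f:P\to\C$ with $\partial f$
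nowhere zero. Replace $f$ by a Fej\'er mean of high order along the orbits.
Then $\partial f$ is still nowhere zero, each $f_p(z)=f(pz)$ is a Laurent
polynomial, and $f_{pt}(z)=f_p(tz)$.

By compactness there are $r,\delta>0$ such that every $f_p$ is injective on each
disc of radius $2\delta$ centered in $A_{3r}$. We may assume that $\epsilon$ is
much smaller than $r$ and $\delta$. Choose a fine cover, and sections
$\sigma_i$ over $U_i$ which stay very near points $p_i\in P$. Write
$\sigma_j=\sigma_it_{ij}$.

For $x\in U_i\cap U_j$ the function $f_{p_j}(z)$ is then uniformly close to
$f_{p_i}(t_{ij}(x)z)$. By Rouch\'e's theorem, for $z\in A_{2r}$ the equation
$$
f_{p_i}\bigl(g_{ij}(z)\bigr)\ =\ f_{p_j}(z)
$$
has exactly one solution $g_{ij}(z)$ within $\delta$ of $t_{ij}(x)z$, and this
solution lies within $\epsilon$ of that point. It is an algebraic holomorphic
function of $z$. Uniqueness shows that it does not depend on $x$, and gives
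(i). It is injective on $A_r$ by Cauchy's estimates.
\end{proof}

Applied to the Hopf bundle over $\CP^k$, this gives exact locally constant
cocycles with $e^k\ne0$ whose values are as near to $G$ as we please. They
cannot be pushed into $G$, since $\CP^k$ is simply connected. A solution of
Ghys's question must therefore involve a different base.

\begin{thebibliography}{KMM}

\bibitem[BBP]{BBP} D. Berwick-Evans, P. Boavida de Brito and D. Pavlov,
\emph{Classifying spaces of infinity-sheaves}, Algebr. Geom. Topol. 24 (2024).

\bibitem[B]{B} R. Bott, \emph{On the Lefschetz formula and exotic
characteristic classes}, Symposia Mathematica X, Academic Press, 1972.

\bibitem[DHI]{DHI} D. Dugger, S. Hollander and D. Isaksen, \emph{Hypercovers
and simplicial presheaves}, Math. Proc. Cambridge Philos. Soc. 136 (2004).

\bibitem[DI]{DI} D. Dugger and D. Isaksen, \emph{Topological hypercovers and
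$\mathbf A^1$-realizations}, Math. Z. 246 (2004).

\bibitem[EM]{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the
$h$-principle}, Amer. Math. Soc., 2002.

\bibitem[Gra]{Gra} A. Gramain, \emph{Le type d'homotopie du groupe des
diff\'eomorphismes d'une surface compacte}, Ann. Sci. \'Ecole Norm. Sup. 6
(1973).

\bibitem[Gr]{Gr} M. Gromov, \emph{Partial differential relations}, Springer,
1986.

\bibitem[H]{H} A. Haefliger, \emph{Homotopy and integrability}, Lecture Notes
in Math. 197, Springer, 1971.

\bibitem[HS]{HS} A. Haefliger and K. Sithanantham, \emph{A proof that
$B\overline\Gamma{}^{\C}_1$ is 2-connected}, Contemp. Math. 12 (1982).

\bibitem[KMM]{KMM} T. Kitano, Y. Mitsumatsu and S. Morita, \emph{Remarks on
flat $S^1$-bundles, $C^\infty$ vs $C^\omega$}, arXiv:2308.16414.

\bibitem[MW]{MW} I. Madsen and M. Weiss, \emph{The stable moduli space of
Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).

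\bibitem[Ma]{Ma} J. Mather, \emph{Integrability in codimension 1}, Comment.
Math. Helv. 48 (1973).

\bibitem[Mo]{Mo} S. Morita, \emph{Nontriviality of the Gelfand--Fuchs
characteristic classes for flat $S^1$-bundles}, Osaka J. Math. 21 (1984).

\bibitem[N$_1$]{N1} S. Nariman, \emph{On powers of the Euler class for flat
circle bundles}, arXiv:1610.00330.

\bibitem[N$_2$]{N2} S. Nariman, \emph{Foliations and diffeomorphism groups},
arXiv:2401.04047.

\bibitem[Ne]{Ne} Yu. Neretin, \emph{A complex semigroup that contains the group
of diffeomorphisms of the circle}, Funct. Anal. Appl. 21 (1987).

\bibitem[Q]{Q} D. Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes
in Math. 341, Springer, 1973.

\bibitem[S$_1$]{S1} G. Segal, \emph{Classifying spaces related to foliations},
Topology 17 (1978).

\bibitem[S$_2$]{S2} G. Segal, \emph{The definition of conformal field theory},
London Math. Soc. Lecture Note Ser. 308, 2004.

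\bibitem[T]{T} W. Thurston, \emph{Foliations and groups of diffeomorphisms},
Bull. Amer. Math. Soc. 80 (1974).

\end{thebibliography}

\end{document}
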